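\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bd}{\mathbf d}
\newcommand{\Nrm}{\mathbf N}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
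\DeclareMathOperator{\rank}{rank}

\title[Rank one twists over number fields]{Rank one twists of elliptic curves with partial $2$-torsion over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over an arbitrary number field which has a rational point of order $2$ and is not isogenous to a curve with full rational $2$-torsion. We prove that $E$ has infinitely many quadratic twists of rank exactly $1$ as soon as one twist has root number $-1$. The proof combines $2$-descent with a result on the factorization of two linear forms and an irreducible binary quadratic form over a number field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Goldfeld \cite{Gol} conjectured that almost all quadratic twists $E^d$ of an elliptic curve $E/\Q$ have rank $0$ or $1$, according as the root number $w(E^d)$ is $+1$ or $-1$. The same is expected over every number field $K$; see \cite{KMR}. In that generality even the following question is open.

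\begin{question}\label{q:main}
Suppose that some quadratic twist of $E/K$ has root number $-1$. Does $E$ have a quadratic twist of rank $1$?
\end{question}

Over $\Q$ the answer is yes, by Gross--Zagier \cite{GZ}, Kolyvagin \cite{Kol} and the non-vanishing theorems of \cite{BFH,MM}, and a proof of Goldfeld's conjecture itself has been announced \cite{OAI}. The Heegner points used over $\Q$ have no known substitute over a general number field. Descent does work over every $K$, and Mazur--Rubin \cite{MR}, Klagsbrun \cite{Kla} and Smith \cite{Smi} have produced many twists of Selmer rank $1$. To conclude that these have a point of infinite order, however, one has to assume something like the finiteness of the Tate--Shafarevich group $\Sha$.

Koymans and Pagano \cite{KP2} drew attention to Question \ref{q:main} and answered it for curves with full rational $2$-torsion that satisfy a genericity condition. Their method, introduced in \cite{KP1}, is to twist $y^2=f(x)$ by a value of the binary quartic form $z^4f(x/z)$, which guarantees a point. When $f$ splits, this form is a product of four linear forms. These can be made simultaneously prime by Kai's number field version \cite{Kai} of the Green--Tao--Ziegler theorem, and then descent is feasible. The related constructions of Zywina \cite{Zyw1,Zyw2} and Koymans--Morgan \cite{KM} also use families whose bad fibres lie over rational points.

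In this paper we treat the case where $f$ has an irreducible quadratic factor. Consider the $2$-isogenous curves
\begin{equation}\label{eq:E}
E\colon y^2=X(X^2+aX+b),\qquad E'\colon y^2=X(X^2-2aX+b'),
\end{equation}
where $a,b\in\cO_K$ and $b':=a^2-4b$, and assume that
\begin{equation}\label{eq:hyp}
\text{neither $b$ nor $b'$ is a square in $K$.}
\end{equation}
The curves $E$ so obtained are exactly those which have a $K$-point of order $2$ and are not $K$-isogenous to a curve with full rational $2$-torsion. We answer Question \ref{q:main} for all of them.

\begin{theorem}[see Theorem \ref{thm:main}]\label{thm:intro}
Let $K$ be a number field and let $E/K$ satisfy \eqref{eq:E} and \eqref{eq:hyp}. The following are equivalent.
\begin{enumerate}
\item Some quadratic twist of $E$ has root number $-1$.
\item For infinitely many $d\in K^\times/K^{\times2}$, the group $E^d(K)$ has rank $1$ and $\Sha(E^d/K)[2^\infty]$ is finite.
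\end{enumerate}
\end{theorem}

The implication (2)$\Rightarrow$(1) is the $2$-parity theorem of T.~and V.~Dokchitser \cite{DD2}. Theorem \ref{thm:main} gives the converse. It also lets one prescribe $d$ at finitely many places, and it provides $X^{1/2-o(1)}$ such twists of norm at most $X$.

By \cite{DD1}, condition (1) can fail only if $K$ is totally imaginary and $E$ acquires good reduction everywhere over an abelian extension. Hence:

\begin{corollary}
Let $E/K$ be as in Theorem \ref{thm:intro}. If $K$ has a real place or $j(E)\notin\cO_K$, then $\rank E(K')=\rank E(K)+1$ for infinitely many quadratic extensions $K'/K$.
\end{corollary}

For instance, $y^2=X(X^2+X+3)$ has infinitely many twists of rank $1$ over every number field containing neither $\sqrt3$ nor $\sqrt{-11}$. Curves without a rational point of order $2$ lead to an irreducible binary cubic form, and our method does not reach them.

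\subsection{Prime values}
The natural analytic input would be that $x$, $z$ and $x^2+axz+bz^2$ are simultaneously prime infinitely often. For $K=\Q$ and definite forms, such theorems are due to Green--Sawhney \cite{GS} and Achenjang--Woo \cite{AW}; the latter apply theirs to twists of rank $2$ over $\Q$. We prove a weaker statement which holds over every number field (Theorem \ref{thm:primes}): the quadratic form is allowed one extra prime factor, which is very small and whose residue symbols we control. This is enough for descent.

The use of a small prime factor goes back to the orthogonality criterion of Daboussi, K\'atai \cite{Kat} and Bourgain--Sarnak--Ziegler \cite{BSZ}. Frantzikinakis and Host \cite{FH} applied that criterion to bounded multiplicative functions evaluated at a quadratic form and several linear forms. We can apply it to primes because the Gowers norm estimate of \cite{Kai} saves an arbitrary power of the logarithm.

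\subsection{Notation and conventions}

\subsubsection{Fields}
We put $n:=[K:\Q]$ and $M:=K(\theta)=K(\sqrt{b'})$, where $\theta^2+a\theta+b=0$. Conjugation and norm for $M/K$ are written $s\mapsto\bar s$ and $\Nm$, and $M_v:=M\otimes_KK_v$. The absolute norm of an ideal is $\Nrm$. The $K$-linear forms $x,z\colon M\to K$ are defined by $\alpha=x(\alpha)-\theta z(\alpha)$, so that $\Nm\alpha=x^2+axz+bz^2$.

\subsubsection{Square classes}
Groups of square classes are regarded as $\F_2$-vector spaces. The Hilbert symbol $[\ ,\ ]_v$ takes values in $\F_2$, and \emph{reciprocity} means that its sum over all places vanishes. For $d\in K^\times/K^{\times2}$, we let $|d|$ be the norm of the product of the primes at which $d$ has odd valuation. The twist $E^d$ is $y^2=X(X^2+adX+bd^2)$.

\subsubsection{Large sets of places}
A finite set $T$ of places of $K$ is \emph{large} if it contains the archimedean places and those dividing $6bb'$, and the rings of $T$-integers $\cO_{K,T}$ and $\cO_{M,T}$ are principal. Finite supersets of large sets are large. If $T$ is large, then $\cO_{M,T}=\cO_{K,T}[\theta]$, and $\theta$ and $\theta-\bar\theta$ are units of this ring. We write $U_K(T)$ and $U_M(T)$ for the groups of $T$-units modulo squares. They consist of the square classes with even valuation outside $T$.

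\section{Outline of proof}

For $\alpha=x-\theta z$ and $d=xz\Nm\alpha\ne0$, the curve $E^d$ has the point
\begin{equation}\label{eq:point}
P=(dx/z,\ d^2/z^2).
\end{equation}
We look for $\alpha$ such that $P$ and $(0,0)$ form a basis of the $2$-Selmer group. We shall take $x$ and $z$ prime, and $\alpha=\xi\pi$ a product of two primes of $M$.

\subsection{Descent}
In \S\ref{sec:local} we choose the behaviour of $\alpha$ on a large set $T$ so that the local conditions at $T$ cut out a Selmer group $V$ of dimension $2$. This is where the root number is used. The primes $x$ and $z$ will be inert in $M$, and each removes one dimension from $V$. The prime $\Nm\xi$ has no effect, provided that one Legendre symbol has the right value. The last prime $\Nm\pi$ can then contribute only the two known classes (\S\ref{sec:rank}).

\subsection{The small prime}
Let $\pi$ have size $H$, and let $\xi$ run through primes of size $(\log H)^{10}$. For two different values $\xi,\xi'$, the four linear forms
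\[
x(\xi\pi),\quad z(\xi\pi),\quad x(\xi'\pi),\quad z(\xi'\pi)
\]
in $\pi\in M\cong K^2$ are pairwise independent. Therefore the errors made in replacing the primality of $x(\xi\pi)$ and $z(\xi\pi)$ by a sieve condition are nearly orthogonal as $\xi$ varies. Their average is then too small to correlate with the primality of $\pi$ (\S\ref{sec:orth}). What remains is a standard sieve problem (\S\ref{sec:primes}). The analytic results we quote are stated in Appendix \ref{app}.

\section{Recollection of $2$-descent}

The material of this section is standard; see \cite[Chapter X]{Sil}, \cite{Cas} and \cite{NSW}.

\subsection{Local conditions}
The module $E^d[2]=E[2]$ is induced from the trivial module $\F_2$ over $M$. Hence $H^1(K,E[2])=M^\times/M^{\times2}$, and similarly at each place. For $d\in K_v^\times$ let
\[
L_v(d)\subset M_v^\times/M_v^{\times2}
\]
be the image of $E^d(K_v)$ under the Kummer map. This map sends $(X,y)$ to $X-d\theta$ whenever that element is invertible. In particular $-d\theta\in L_v(d)$.

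The local Tate pairing is $\langle s,s'\rangle_v=\sum_{\tilde v\mid v}[s,\overline{s'}]_{\tilde v}$, and $L_v(d)$ is its own orthogonal complement. We have
\begin{equation}\label{eq:proj}
\langle s,c\rangle_v=[\Nm s,c]_v\qquad(c\in K_v^\times).
\end{equation}
Put $W_v(d):=\Nm L_v(d)\subset K_v^\times/K_v^{\times2}$. This is the image of the map $(X,y)\mapsto X$ used in descent by $2$-isogeny. Its orthogonal complement $W_v(d)^\perp$ under the Hilbert symbol is the corresponding group for $E'$. By \eqref{eq:proj}, for $c\in K_v^\times$ we have
\begin{equation}\label{eq:perp}
c\in L_v(d)\iff c\in W_v(d)^\perp .
\end{equation}

\begin{lemma}[local conditions at good primes]\label{lem:good}
Let $\fq\nmid6bb'$ be a prime of $K$ and let $d\in K_\fq^\times$.
\begin{enumerate}
\item If $d$ has even valuation, then $L_\fq(d)$ and $W_\fq(d)$ are the groups of unit classes.
\item If $d$ has odd valuation and $\fq$ is inert in $M$, then $L_\fq(d)=\langle-d\theta\rangle$ and $W_\fq(d)=\langle b\rangle$.
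\item If $d$ has odd valuation and $\fq$ splits in $M$, write $\theta=(\theta_1,\theta_2)\in K_\fq\times K_\fq$. Then
\[
L_\fq(d)=\bigl\langle(-d\theta_1,-d\theta_2),\ (\theta_1(\theta_1-\theta_2),\,d(\theta_1-\theta_2))\bigr\rangle
\]
and $W_\fq(d)=\langle b,d\theta_1\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1) the curve $E^d$ has good reduction. Otherwise it has type $\mathrm I_0^*$, so $E^d(K_\fq)$ has no point of order $4$ and $E^d(K_\fq)/2E^d(K_\fq)$ is generated by the $2$-torsion. The listed elements are the images of $(0,0)$ and $(d\theta_1,0)$.
\end{proof}

\subsection{Selmer groups of local data}
A \emph{local datum} is a family $\bd=(d_v)_{v\in T}$ with $T$ large and $d_v\in K_v^\times$. It need not come from an element of $K^\times$. Define
\begin{align*}
V(\bd)&:=\{s\in U_M(T): s\in L_v(d_v)\text{ for all }v\in T\},\\
A(\bd)&:=\{c\in U_K(T): c\in W_v(d_v)\text{ for all }v\in T\},\\
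A'(\bd)&:=\{c\in U_K(T): c\in W_v(d_v)^\perp\text{ for all }v\in T\},
\end{align*}
and $u(\bd):=\sum_{v\in T}(\dim W_v(d_v)-1)$. Since $b'$ is a square in $M$, it lies in $A'(\bd)$ by \eqref{eq:perp}. The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} for the module $\F_2$ reads
\begin{equation}\label{eq:GW}
\dim A(\bd)-\dim A'(\bd)=u(\bd).
\end{equation}

If all $d_v$ are equal to one $T$-unit $d$, then $V(\bd)=\Sel_2(E^d/K)$, and $u(d):=u(\bd)$ does not depend on $T$. Interchanging $E$ and $E'$ interchanges $A$ and $A'$, so it changes the sign of $u(d)$. Finally,
\begin{equation}\label{eq:parity}
(-1)^{\dim\Sel_2(E^d/K)-1}=(-1)^{u(d)}=w(E^d).
\end{equation}
Indeed, both exponents have the parity of the $2^\infty$-Selmer corank by theorems of Cassels, and this parity is given by the root number because $E(K)[2]\neq0$. See \cite{DD2} and \cite[\S2 and Theorem 5.1]{Dok}.

\section{Choice of local conditions}\label{sec:local}

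In this section we fix $d_0\in K^\times$ such that $u(d_0)$ is odd and positive, and a large set $T_0$ such that $d_0$ is a $T_0$-unit. To \emph{adjoin} a prime $\fq\notin T$ to a local datum means to add $\fq$ to $T$ and to take a uniformizer as $d_\fq$.

The next proposition follows the method of Mazur--Rubin \cite{MR}. It is close to results of Klagsbrun \cite{Kla}, who also exploits the freedom to choose between $E$ and $E'$.

\begin{proposition}[a Selmer group of dimension two]\label{prop:datum}
There is a local datum $\bd=(d_v)_{v\in T}$ with $T\supset T_0$ such that:
\begin{enumerate}
\item $d_v\in d_0K_v^{\times2}$ for all $v\in T_0$;
\item $\dim V(\bd)=2$, and $\Nm\colon V(\bd)\to K^\times/K^{\times2}$ is injective;
\item $\sum_{v\in T}[b',d_v]_v=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with the datum $(d_0)_{v\in T_0}$.

\emph{Step 1: making $A'$ minimal.}
Suppose that the current datum has $u>0$ and $A'\neq\langle b'\rangle$. By \eqref{eq:GW} we can pick $c\in A$ and $c'\in A'$, both outside $\langle b'\rangle$. By Chebotarev's theorem there is a prime $\fq\notin T$ modulo which $b'$ is a residue and $c,c'$ are non-residues. Adjoin it.

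Let $c''$ belong to the new group $A'$. Then $[c,c'']_v=0$ for all $v\ne\fq$, so $[c,c'']_\fq=0$ by reciprocity. Thus $c''$ has even valuation at $\fq$. By Lemma \ref{lem:good}(3) it is orthogonal to a class of odd valuation, so it is a square at $\fq$. Hence the new $A'$ is a subgroup of the old one and does not contain $c'$. By the same lemma, $u$ increases by $1$ if $b$ is a non-residue modulo $\fq$, and is unchanged otherwise.

Repeating this, we reach $A'=\langle b'\rangle$. If $b$ is a non-residue at an odd number of the adjoined primes, adjoin one more prime at which $b'$ is a residue and $b$ is not. There $W_\fq^\perp$ is trivial, so $A'$ does not change. Now $u$ is odd.

\emph{Step 2: passing to a global twist.}
Adjoin a prime $\fq_1$ at which both $b$ and $b'$ are non-residues; it exists by \eqref{eq:hyp}. By Dirichlet's theorem for ray classes, there is a prime element $d_1$ of $\cO_{K,T}$ lying in $d_vK_v^{\times2}$ for all $v\in T$. Let $\fq_2$ be the prime it generates. The sums of $[b,d_1]_v$ and of $[b',d_1]_v$ over $T_0$ vanish, by reciprocity for $d_0$. So do the sums over the primes of Step 1. Reciprocity therefore shows that $b$ and $b'$ are non-residues at $\fq_2$ as well.

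Replace the datum by $(d_1)_{v\in T\cup\{\fq_2\}}$. By Lemma \ref{lem:good}(2), $W_{\fq_1}$ and $W_{\fq_2}$ are the groups of unit classes. Hence we still have $A'=\langle b'\rangle$ and $u$ odd. By \eqref{eq:parity}, the group $V=\Sel_2(E^{d_1}/K)$ has even dimension. It is non-trivial, since it contains $-d_1\theta$, whose norm is the class of $b$. Conditions (1) and (3) hold.

If $s\in V$ has square norm, then by Hilbert's Theorem 90 it is represented by some $c\in K^\times$. As $M/K$ is unramified outside $T$, \eqref{eq:perp} gives $c\in A'=\langle b'\rangle$, and so $s=1$. Thus $\Nm$ is injective on $V$.

\emph{Step 3: cutting down $V$.}
If $\dim V>2$, pick $s\in V\setminus\{1\}$ and adjoin a prime $\fq$ at which $b'$ and $\Nm s$ are non-residues. Then $\fq$ is inert and $s$ is a non-square unit of $M_\fq$. If $s'$ belongs to the new group $V$, then $\langle s,s'\rangle_\fq=0$ by reciprocity, so $s'$ has even valuation at $\fq$. By Lemma \ref{lem:good}(2), the new $V$ therefore consists of the elements of the old one that are squares in $M_\fq$. This is a subgroup of index $2$.

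We reach $\dim V=2$ after an even number of such steps. Each step changes the sum in (3) by $1$, so (3) holds at the end.
\end{proof}

Fix such a datum and write $V:=V(\bd)$. For $\lambda=(\lambda_v)\in\prod_{v\in T}K_v^\times$, define a linear form on $V$ by
\[
f_\lambda(s):=\sum_{v\in T}\langle s,\lambda_v\rangle_v=\sum_{v\in T}[\Nm s,\lambda_v]_v .
\]

\begin{proposition}[local points]\label{prop:points}
There are $\mathbf x=(x_v)$ and $\mathbf z=(z_v)$ in $\prod_{v\in T}K_v^\times$ such that:
\begin{enumerate}
\item $x_vz_v\Nm(x_v-\theta z_v)\in d_vK_v^{\times2}$ for all $v\in T$;
\item $\sum_{v\in T}[b',x_v]_v=\sum_{v\in T}[b',z_v]_v=1$;
\item $f_{\mathbf x}$ and $f_{\mathbf z}$ form a basis of the dual of $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\Nm V$ has order $4$, there is $s_2\in V$ with $c:=\Nm s_2\notin\langle b'\rangle$. As a class in $M^\times/M^{\times2}$, the element $c$ is non-trivial and has square norm, so it is not in $V$. By \eqref{eq:perp} there is $v_0\in T$ with $c\notin W_{v_0}(d_{v_0})^\perp$.

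Every class in $L_v(d_v)$ is the image of a point that is not $2$-torsion. Write the first coordinate of such a point as $d_vt_v$. Its image is $d_v(t_v-\theta)$, and the equation of the curve gives
\begin{equation}\label{eq:t}
t_v\Nm(t_v-\theta)\in d_vK_v^{\times2}.
\end{equation}
Choose the points so that $[c,\Nm(t_v-\theta)]_v$ is $1$ for $v=v_0$ and $0$ for the other $v\in T$. Put $t=(t_v)$.

For $s\in V$ we have
\[
f_\bd(s)=\sum_{v\in T}\langle s,-d_v\theta\rangle_v+\sum_{v\in T}\langle s,-\theta\rangle_v=0,
\]
by isotropy of $L_v(d_v)$ and by reciprocity. So \eqref{eq:t} gives $f_t(s_2)=1$. As $b'$ is orthogonal to norms, \eqref{eq:t} and Proposition \ref{prop:datum}(3) also give $\sum_{v\in T}[b',t_v]_v=0$.

Let $s_1$ generate the kernel of $f_t$. A non-trivial class in $U_K(T)$ is non-trivial at some $v\in T$: otherwise its square root would generate an unramified extension split at $T$, whereas $\cO_{K,T}$ is principal. Thus $\sum_v[\Nm s_1,-]_v$ and $\sum_v[b',-]_v$ are non-zero linear forms on $\prod_{v\in T}K_v^\times/K_v^{\times2}$. Choose $\mathbf z$ at which both equal $1$, and put $x_v:=t_vz_v$. Then (1) and (2) hold. So does (3), because $f_{\mathbf x}=f_{\mathbf z}+f_t$, with $f_{\mathbf z}(s_1)=1$, $f_t(s_1)=0$ and $f_t\ne0$.
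\end{proof}

\section{Prime values and the Cram\'er model}\label{sec:primes}

In this section and the next, $T$ is any large set, and for each $v\in T$ we are given $\alpha_v=x_v-\theta z_v\in M_v$ with $x_vz_v\Nm\alpha_v\ne0$. Implied constants may depend on these data.

\begin{definition}\label{def:good}
A pair $(\xi,\pi)\in\cO_M^2$ is \emph{good} if the following hold, where $\xi\pi=x-\theta z$.
\begin{enumerate}
\item For all $v\in T$, the elements $x$, $z$, $\Nm(\xi\pi)$ lie in the square classes of $x_v$, $z_v$, $\Nm\alpha_v$ respectively.
\item The elements $x$, $z$, $\Nm\xi$, $\Nm\pi$ are prime in $\cO_{K,T}$.
\item For all $v\in T$, the element $\xi$ is a square in $M_v$.
\item $\Nm\pi$ is a quadratic non-residue modulo $\Nm\xi$ in $\cO_{K,T}$.
\end{enumerate}
\end{definition}

For $x,z\in\cO_{K,T}$ and a prime $\fp\notin T$, observe that
\begin{equation}\label{eq:coprime}
\fp\text{ divides two of }x,\ z,\ \Nm(x-\theta z)\quad\Longrightarrow\quad\fp^2\mid\Nm(x-\theta z),
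\end{equation}
because $\fp$ then divides both $x$ and $z$. In view of (4), the four primes in (2) are therefore pairwise non-associate.

\begin{theorem}[prime values up to a small factor]\label{thm:primes}
For large $X$, the number of square classes $d=xz\Nm(\xi\pi)$ with $(\xi,\pi)$ good and $|d|\le X$ is $\gg X^{1/2}(\log X)^{-20n-3}$.
\end{theorem}

The proof will be completed in \S\ref{sec:orth}.

\subsection{First reductions}
After multiplying the $\alpha_v$ by the square of an integer, we may assume that they are integral at the finite places. Choose $\alpha_0\in\cO_M$ close to $\alpha_v$ at all finite $v\in T$. Let $\fm$ be a high power of the product of these primes, and put $\cC:=\alpha_0+\fm\cO_M$. We can arrange that at each finite $v\in T$ the elements
\[
x(\alpha)/x_v,\qquad z(\alpha)/z_v,\qquad\alpha/\alpha_v\qquad(\alpha\in\cC),
\]
and all elements of $1+\fm\cO_M$, are squares of units. Then there are fractional ideals $\fa_1,\fa_2$ of $K$ and an ideal $\fb$ of $\cO_M$, supported above $T$, such that
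\[
x(\alpha)\fa_1^{-1},\qquad z(\alpha)\fa_2^{-1},\qquad\alpha\fb^{-1}
\]
are integral and prime to $T$ for all $\alpha\in\cC$. With $\fq_0:=\fm\fb^{-1}$, the set $\cC$ is a class generating $\fb/\fq_0\fb$. It is stable under multiplication by $1+\fm\cO_M$.

Let $\Omega$ and $\Omega'$ be open balls in $M\otimes\R$ centred at $(\alpha_v)_{v\mid\infty}$ and at $1$. Take them so small that $\overline{\Omega'}$ consists of invertible squares, and that on $\overline{\Omega'}\cdot\overline\Omega$ the values of $x$, $z$, $\Nm$ stay in the required square classes at each archimedean place.

We shall use the following remark, for both $M$ and $K$. In any dilate of a fixed compact subset of $(M\otimes\R)^\times$, a principal ideal has $O(1)$ generators, since the quotient of two of them is a unit with bounded conjugates.

Let $H$ be large, and put
\[
Y:=(\log H)^{10},\qquad Q:=\exp\bigl((\log H)^{1/10}\bigr),\qquad\cA:=\cC\cap H\Omega .
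\]
By Theorem \ref{thm:Mitsui}, the set $(1+\fm\cO_M)\cap Y\Omega'$ contains $\gg Y^{2n}/\log Y$ prime elements $\xi$. Only $O(Y^n)$ of them have degree $2$ over $K$. For the others, $\fp_\xi:=(\Nm\xi)$ is a prime of $K$ outside $T$ which splits in $M$. Keep one $\xi$ for each prime $\fp_\xi$ that occurs, and call the resulting set $\cP$. By the remark above,
\begin{equation}\label{eq:pool}
\#\cP\ge Y .
\end{equation}
Every $(\xi,\pi)\in\cP\times\cA$ satisfies conditions (1) and (3) of Definition \ref{def:good}.

With the notation of Appendix \ref{app}, define for $\alpha\in\cC$
\begin{align*}
\Lambda_1(\alpha)&:=\Lambda^{\fa_1}(x(\alpha)),&\Lambda_2(\alpha)&:=\Lambda^{\fa_2}(z(\alpha)),\\
\Lambda_1^\sharp(\alpha)&:=\Lambda^{\fa_1}_Q(x(\alpha)),&\Lambda_2^\sharp(\alpha)&:=\Lambda_Q^{\fa_2}(z(\alpha)).
\end{align*}
Let $\vartheta(\pi)$ be $\log\Nrm(\pi\fb^{-1})$ if $\pi\fb^{-1}$ is a prime ideal, and $0$ otherwise. Let $\rho_\xi(\pi)$ be $1$ if $\Nm\pi$ is a non-residue modulo $\fp_\xi$, and $0$ otherwise.

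\subsection{The count for the model}

\begin{proposition}[lower bound for the model]\label{prop:model}
Uniformly in $\xi\in\cP$, we have
\[
\sum_{\pi\in\cA}\vartheta(\pi)\rho_\xi(\pi)\Lambda_1^\sharp(\xi\pi)\Lambda_2^\sharp(\xi\pi)\gg H^{2n}.
\]
\end{proposition}

\begin{proof}
Put $\nu(\pi):=\Nrm\bigl(x(\xi\pi)z(\xi\pi)\fa_1^{-1}\fa_2^{-1}\bigr)$. The sum is $c_Q^2$ times the total weight $\vartheta\rho_\xi$ of those $\pi\in\cA$ for which $\nu(\pi)$ has no prime factor below $Q$.

The primes of $T$ do not contribute to $\nu(\pi)$. Nor does $\fp_\xi$ when $\rho_\xi(\pi)=1$, by \eqref{eq:coprime}. Set $g(\fp):=0$ for these primes. For any other $\fp$, exactly $2(\Nrm\fp-1)$ classes $\pi\in(\cO_M/\fp\cO_M)^\times$ satisfy $x(\xi\pi)z(\xi\pi)\equiv0$. Their proportion is
\[
g(\fp):=\frac{2}{\Nrm\fp-1}\ \text{ if $\fp$ splits},\qquad
g(\fp):=\frac{2}{\Nrm\fp+1}\ \text{ if $\fp$ is inert}.
\]
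For a rational prime $p$ put $g(p):=1-\prod_{\fp\mid p}(1-g(\fp))$, and extend $g$ multiplicatively to squarefree integers. As $\Nrm\fp\ge5$ outside $T$, we have $g(p)\le\min(4n/p,\,1-2^{-n})$. So Lemma \ref{lem:sieve} applies, with an exponent $s$ depending only on $n$.

Let $k\le Q^s$ be a product of distinct primes below $Q$. Let $\fq_k\subset\cO_M$ be the product of $\fq_0$, of $\fp_\xi$, and of the primes $\fp\mid k$ with $g(\fp)\ne0$. There is $R=Q^{O(1)}$ with $\Nrm\fq_k\le R$ for all such $k$. A prime $\pi\fb^{-1}$ with $\pi\in\cA$ has norm $\asymp H^{2n}$, so it does not divide $\fq_k$. Among the generators of $\fb/\fq_k\fb$ lying in $\cC$, the conditions $\rho_\xi(\pi)=1$ and $k\mid\nu(\pi)$ select the proportion $g(k)/2$. Theorem \ref{thm:Mitsui} now gives
\[
\sum_{\pi\in\cA,\ k\mid\nu(\pi)}\vartheta(\pi)\rho_\xi(\pi)=g(k)\mathcal X+r_k,
\qquad\mathcal X:=\frac{\kappa H^{2n}}{2\varphi(\fq_0)},
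\]
where
\[
r_k\ll H^{2n}\bigl(g(k)H^{\beta(\fq_k)-1}+Re^{-c\sqrt{\log H}}\bigr).
\]

We claim that $\sum_k|r_k|=o(H^{2n})$. The second term is negligible, and so is the first when $\beta(\fq_k)\le1-c/\log R$. By Lemma \ref{lem:Siegel}, all remaining zeros are the same zero $\beta$ of one primitive character, say of conductor $\ff$. Let $k_0$ be the product of the rational primes lying below those prime factors of $\ff$ that do not divide $\fq_0\fp_\xi$. If $\ff\mid\fq_k$, then $k_0\mid k$ and $\ff\mid\fq_{k_0}$, so $\Nrm\ff\ll(Yk_0)^{4n}$. These $k$ contribute
\[
\ll H^{2n}H^{\beta-1}g(k_0)\prod_{p<Q}(1+g(p))\ll H^{2n}H^{\beta-1}k_0^{-1/2}(\log H)^n .
\]
This is $o(H^{2n})$ if $k_0>(\log H)^{4n}$. Otherwise $\Nrm\ff\le(\log H)^{O(1)}$, so Siegel's bound gives $1-\beta\gg(\log H)^{-1/2}$, and the same conclusion holds. This proves the claim. In fact the estimates give $\sum_k|r_k|\ll H^{2n}/\log H$.

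Since $c_Q^2\ll(\log Q)^2=(\log H)^{1/5}$, Lemma \ref{lem:sieve} shows that our sum is at least
\[
\tfrac12\mathcal X\,c_Q^2\prod_{p<Q}(1-g(p))-o(H^{2n}).
\]
The factor $(1-g(\fp))(1-\Nrm\fp^{-1})^{-2}$ is positive and at least $1-O(\Nrm\fp^{-2})$ for every $\fp$. Hence $c_Q^2\prod_{p<Q}(1-g(p))\gg1$.
\end{proof}

\section{Averaging over the small prime}\label{sec:orth}

For $\xi\in\cP$, define a function on $\cA$ by
\[
F_\xi(\pi):=\rho_\xi(\pi)\cdot\bigl(\Lambda_1\Lambda_2-\Lambda_1^\sharp\Lambda_2^\sharp\bigr)(\xi\pi).
\]
It satisfies $|F_\xi|\ll(\log H)^2$.

\begin{proposition}[near orthogonality]\label{prop:orth}
For every $B>0$ and all distinct $\xi,\xi'\in\cP$,
\[
\sum_{\pi\in\cA}F_\xi(\pi)F_{\xi'}(\pi)\ll_BH^{2n}(\log H)^{-B}.
\]
\end{proposition}

\begin{proof}
The kernels of the four forms $x(\xi\pi)$, $z(\xi\pi)$, $x(\xi'\pi)$, $z(\xi'\pi)$ are the lines
\[
\xi^{-1}\theta K,\qquad\xi^{-1}K,\qquad\xi'^{-1}\theta K,\qquad\xi'^{-1}K
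\]
in $M$. Two of them can coincide only if $\xi/\xi'\in\theta^jK^\times$ for some $j\in\{0,\pm1\}$. An element of $\theta^jK^\times$ has the same valuation at the two primes above $\fp_\xi$, and $\xi/\xi'$ does not. So the lines are distinct, and each form maps the kernel of any other onto $K$.

Put $m:=\Nrm(\fm\fp_\xi\fp_{\xi'})\ll Y^{4n}$. Divide $\cC$ into at most $m^{2n}$ classes $\pi_0+m\cO_M$, with $\pi_0$ of size $O(m)$. On each class $\rho_\xi\rho_{\xi'}$ is constant. Substitute $\pi=\pi_0+m\pi_1$ with $\pi_1\in\cO_M\cong\Z^{2n}$. The four forms become affine maps from $\Z^{2n}$ to $\fa_1\cong\Z^n$ or $\fa_2\cong\Z^n$, all of whose coefficients are $O(Ym)=(\log H)^{O(1)}$. The variable $\pi_1$ runs through a convex set of size $O(H)$.

Expand $F_\xi$ and $F_{\xi'}$ using
\[
\Lambda_1\Lambda_2-\Lambda_1^\sharp\Lambda_2^\sharp=(\Lambda_1-\Lambda_1^\sharp)\Lambda_2+\Lambda_1^\sharp(\Lambda_2-\Lambda_2^\sharp).
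\]
We obtain four sums, each of a product of four functions evaluated at our affine maps. Each function is $O(\log H)$ on the relevant box. In each product one of the functions is $\Lambda^{\fa_i}-\Lambda_Q^{\fa_i}$, whose $U^3$-norm is smaller than any power of $1/\log H$ by Theorem \ref{thm:Gowers}. Divide the functions by a constant times $\log H$ and apply Theorem \ref{thm:vN}. This normalization, the size of the coefficients and the number of classes each cost a fixed power of $\log H$, so the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:primes}]
Let $F:=(\#\cP)^{-1}\sum_{\xi\in\cP}F_\xi$. By Proposition \ref{prop:orth} and \eqref{eq:pool},
\[
\sum_{\pi\in\cA}F(\pi)^2\ll H^{2n}\left(\frac{(\log H)^4}{\#\cP}+(\log H)^{-6}\right)\ll H^{2n}(\log H)^{-6}.
\]
As $\vartheta\ll\log H$ on $\cA$, the Cauchy--Schwarz inequality gives
\[
\sum_{\pi\in\cA}\vartheta(\pi)F(\pi)\ll H^{2n}(\log H)^{-2}.
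\]
Together with Proposition \ref{prop:model}, this shows that for some $\xi\in\cP$
\begin{equation}\label{eq:lower}
\sum_{\pi\in\cA}\vartheta(\pi)\rho_\xi(\pi)\Lambda_1(\xi\pi)\Lambda_2(\xi\pi)\gg H^{2n}.
\end{equation}

A non-zero term of \eqref{eq:lower} gives a good pair, unless the prime $\pi\fb^{-1}$ has degree $2$ over $K$, or one of $x\fa_1^{-1}$, $z\fa_2^{-1}$ is a higher power of a prime. The first exception occurs for $O(H^n)$ values of $\pi$. The second occurs for at most $H^{n/2+o(1)}$ values of $x$ or $z$, each of which comes from $O(H^n)$ values of $\pi$. Hence $(\xi,\pi)$ is good for $\gg H^{2n}(\log H)^{-3}$ values of $\pi\in\cA$.

The corresponding classes satisfy $|d|\ll(YH)^{4n}$. Each class has odd valuation at exactly four primes outside $T$. It thus determines $\pi\fb^{-1}$, and hence $\pi$, up to $O(1)$ choices. It remains to choose $H$ so that $(YH)^{4n}$ is a small constant multiple of $X$.
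\end{proof}

\section{Twists of rank one}\label{sec:rank}

\begin{theorem}[rank one twists]\label{thm:main}
Let $E/K$ satisfy \eqref{eq:E} and \eqref{eq:hyp}. Let $d_0\in K^\times$ satisfy $w(E^{d_0})=-1$, and let $\Sigma$ be a finite set of places of $K$. For large $X$ there are
\[
\gg X^{1/2}(\log X)^{-20n-3}
\]
classes $d\in K^\times/K^{\times2}$ with $|d|\le X$ such that $d\in d_0K_v^{\times2}$ for all $v\in\Sigma$, the group $E^d(K)$ has rank $1$, and $\Sha(E^d/K)[2^\infty]$ is finite.
\end{theorem}

\begin{proof}
By \eqref{eq:parity}, $u(d_0)$ is odd. The hypotheses and the conclusion are unchanged if we interchange $E$ and $E'$, so we may assume $u(d_0)>0$. Choose a large set $T_0\supset\Sigma$ such that $d_0$ is a $T_0$-unit. Take $T$, $\bd$, $V$, $\mathbf x$, $\mathbf z$ from Propositions \ref{prop:datum} and \ref{prop:points}.

By Theorem \ref{thm:primes}, it suffices to verify the conclusion for $d=xz\Nm(\xi\pi)$, where $(\xi,\pi)$ is any good pair for these data. We have $d\in d_vK_v^{\times2}$ for all $v\in T$, which gives the condition at $\Sigma$.

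By Proposition \ref{prop:points}(2) and reciprocity, $b'$ is a non-residue modulo $x$ and modulo $z$. So these two primes are inert in $M$. Consequently every element of $\Sel_2(E^d/K)$ lies in the group generated by $U_M(T)$ and $x,z,\xi,\bar\xi,\pi,\bar\pi$. We claim that the map
\begin{equation}\label{eq:val}
\Sel_2(E^d/K)\longrightarrow\F_2^2
\end{equation}
given by the valuations at $\pi$ and $\bar\pi$ is injective. Let
\[
s=e\,x^iz^j\xi^k\bar\xi^{\,l},\qquad e\in U_M(T),\quad i,j,k,l\in\{0,1\},
\]
be an element of its kernel.

\emph{The conditions at $T$.}
Since $\xi$ and $\bar\xi$ are squares at $T$, we have $ex^iz^j\in L_v(d_v)$ for all $v\in T$. For $s'\in V$, isotropy and reciprocity give
\[
0=\sum_{v\in T}\langle s',ex^iz^j\rangle_v=i\,f_{\mathbf x}(s')+j\,f_{\mathbf z}(s').
\]
By Proposition \ref{prop:points}(3) we get $i=j=0$, and therefore $e\in V$.

\emph{The condition at $\fp=(\Nm\xi)$.}
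By reciprocity in $M$ and Definition \ref{def:good}(3), every unit of $\cO_{M,T}$ is a square at $\xi$ and at $\bar\xi$. This applies to $e$, $-1$, $\theta$ and $\theta-\bar\theta$. Identify $M_\fp$ with $K_\fp\times K_\fp$, the first factor being the completion at $\xi$. Lemma \ref{lem:good}(3) becomes
\[
L_\fp(d)=\langle(d,1),\ (1,d)\rangle .
\]
Write $\xi=(\varpi,\sigma)$ with $\varpi$ a uniformizer and $\sigma$ a unit, so that $\bar\xi=(\sigma,\varpi)$. From $x\equiv\theta z\pmod\xi$ we see that the unit $xz$ is a square in $K_\fp$. Thus $d=\varpi\sigma\varepsilon$ modulo squares, where $\varepsilon:=\Nm\pi$ is a non-square unit by Definition \ref{def:good}(4).

Comparing valuations, we find that $s\in L_\fp(d)$ means
\[
(\varpi^k\sigma^l,\ \sigma^k\varpi^l)=(d^k,\ d^l)
\]
modulo squares. That is, $\sigma^{k+l}=\varepsilon^k=\varepsilon^l$ modulo squares. The second equality forces $k=l$, and then the first forces $k=l=0$.

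\emph{The conditions at $x$ and $z$.}
Now $s=e$ is a unit at these two inert primes. By Lemma \ref{lem:good}(2) it is a square there, so $\Nm e$ is a residue modulo $x$ and modulo $z$. By reciprocity $f_{\mathbf x}(e)=f_{\mathbf z}(e)=0$. Hence $e=1$ by Proposition \ref{prop:points}(3), and the claim is proved.

The Kummer classes of $(0,0)$ and of the point $P$ in \eqref{eq:point} are $-d\theta$ and $d\xi\pi/z$. Their images under \eqref{eq:val} are $(1,1)$ and $(0,1)$. It follows that
\[
E^d(K)/2E^d(K)=\Sel_2(E^d/K)\cong\F_2^2 .
\]
Since $E^d(K)[2]$ has order $2$, the rank of $E^d(K)$ is $1$. Moreover $\Sha(E^d/K)[2]=0$, so the $2$-primary part of $\Sha(E^d/K)$ vanishes.
\end{proof}

\appendix

\section{Results from analytic number theory}\label{app}

\subsection{Gowers uniformity}
Let $\fa$ be a non-zero fractional ideal of $K$, identified with $\Z^n$ by a basis chosen as in \cite[\S3]{Kai}. For $y\in\fa$, let $\Lambda^\fa(y)$ be $\log\Nrm\fp$ if $y\fa^{-1}$ is a positive power of a prime $\fp$, and $0$ otherwise. The Cram\'er model $\Lambda_Q^\fa(y)$ equals
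\[
c_Q:=\frac{1}{\operatorname{res}_{s=1}\zeta_K(s)}\prod_{p<Q}\prod_{\fp\mid p}\Bigl(1-\frac1{\Nrm\fp}\Bigr)^{-1}\asymp\log Q
\]
if $y\fa^{-1}$ is coprime to all rational primes $p<Q$, and $0$ otherwise. Gowers norms are normalized as in \cite[Definition 2.1]{Kai}. We use them only to pass from the first of the next two theorems to the second.

\begin{theorem}[{Kai \cite[Corollary 9.2]{Kai}}]\label{thm:Gowers}
Let $N$ be large and let $(\log N)^{1/100}<\log Q<(\log N)^{1/3}$. For every $B>0$,
\[
\|\Lambda^\fa-\Lambda_Q^\fa\|_{U^3([-N,N]^n)}\ll_{K,B}(\log N)^{-B}.
\]
\end{theorem}

\begin{theorem}[{generalized von Neumann theorem, a case of \cite[Theorem D.3]{Kai}}]\label{thm:vN}
Let $N$ be large and $1\le L\le(\log N)^{O(1)}$. Let $\psi_1,\dots,\psi_4\colon\Z^D\to\Z^n$ be affine maps with linear coefficients at most $L$ and constant terms at most $LN$ in size. Suppose that for $i\ne j$ the linear part of $\psi_i$ has rank $n$ on the kernel of the linear part of $\psi_j$. Let $f_1,\dots,f_4$ be functions on $\Z^n$ bounded by $1$, one of which has $U^3$-norm at most $\delta$ on $[-(D+1)LN,(D+1)LN]^n$. Then for every convex body $C\subset[-N,N]^D$,
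\[
\sum_{y\in C\cap\Z^D}\prod_{i=1}^4f_i(\psi_i(y))\ll_{D,n}N^DL^D\delta^{1/(2D+2)}.
\]
\end{theorem}

\subsection{Prime elements in congruence classes}
Fix a non-zero ideal $\fb\subset\cO_M$ and a non-empty bounded convex open set $\Omega$ whose closure lies in $(M\otimes\R)^\times$. Define $\vartheta$ on $\fb$ as in \S\ref{sec:primes}, and put $\varphi(\fq):=\#(\cO_M/\fq)^\times$. The following is the main theorem of \cite{KaiMit}, with the secondary term estimated in absolute value.

\begin{theorem}[Mitsui's theorem with Siegel zeros]\label{thm:Mitsui}
There are $\kappa,c>0$ such that for every ideal $\fq\subset\cO_M$ with $\Nrm\fq<e^{c\sqrt{\log H}}$ and every generator $\alpha$ of $\fb/\fq\fb$,
\[
\sum_{\pi\in H\Omega\cap(\alpha+\fq\fb)}\vartheta(\pi)=\frac{\kappa H^{2n}}{\varphi(\fq)}\Bigl(1+O\bigl(H^{\beta(\fq)-1}\bigr)\Bigr)+O\bigl(H^{2n}e^{-c\sqrt{\log H}}\bigr).
\]
Here $\beta(\fq)<1$ is the exceptional zero of a real Hecke character modulo $\fq$. The term containing it is omitted if there is no such zero.
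\end{theorem}

After decreasing $c$, we also have the following classical facts; see for example \cite[Theorem 6.1]{Kai}.

\begin{lemma}[Landau--Page, Siegel]\label{lem:Siegel}
For $R\ge2$, the primitive real Hecke characters of $M$ whose conductor $\ff$ has norm at most $R$ have in total at most one real zero $\beta>1-c/\log R$. It satisfies $1-\beta\gg_\epsilon\Nrm\ff^{-\epsilon}$ for every $\epsilon>0$.
\end{lemma}

\subsection{The sieve}

\begin{lemma}[{fundamental lemma, see \cite[Chapter 6]{IK}}]\label{lem:sieve}
For each $n\ge1$ there is $s\ge1$ with the following property. Let $g$ be multiplicative with $0\le g(p)\le\min(4n/p,\,1-2^{-n})$. Let $(a_\nu)_{\nu\ge1}$ be non-negative and finitely supported, let $\mathcal X>0$, and write $\sum_{k\mid\nu}a_\nu=g(k)\mathcal X+r_k$. Then, with $P(Q):=\prod_{p<Q}p$,
\[
\sum_{(\nu,P(Q))=1}a_\nu\ \ge\ \frac{\mathcal X}2\prod_{p<Q}(1-g(p))-\sum_{k\le Q^s,\ k\mid P(Q)}|r_k| .
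\]
\end{lemma}

\begin{thebibliography}{99}
\bibitem{AW} N.~Achenjang and K.~Woo, \emph{Prime values of linear forms and a quadratic form: one proof and two arithmetic applications}, arXiv:2611.16062.
\bibitem{BSZ} J.~Bourgain, P.~Sarnak and T.~Ziegler, \emph{Disjointness of Moebius from horocycle flows}, Dev. Math. \textbf{28}, Springer, 2013, 67--83.
\bibitem{BFH} D.~Bump, S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. \textbf{102} (1990), 543--618.
\bibitem{Cas} J.~W.~S.~Cassels, \emph{Arithmetic on curves of genus 1. VIII}, J. Reine Angew. Math. \textbf{217} (1965), 180--199.
\bibitem{Dok} T.~Dokchitser, \emph{Notes on the parity conjecture}, arXiv:1009.5389.
\bibitem{DD1} T.~Dokchitser and V.~Dokchitser, \emph{Elliptic curves with all quadratic twists of positive rank}, Acta Arith. \textbf{137} (2009), 193--197.
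\bibitem{DD2} T.~Dokchitser and V.~Dokchitser, \emph{Root numbers and parity of ranks of elliptic curves}, J. Reine Angew. Math. \textbf{658} (2011), 39--64.
\bibitem{FH} N.~Frantzikinakis and B.~Host, \emph{Higher order Fourier analysis of multiplicative functions and applications}, J. Amer. Math. Soc. \textbf{30} (2017), 67--157.
\bibitem{Gol} D.~Goldfeld, \emph{Conjectures on elliptic curves over quadratic fields}, Lecture Notes in Math. \textbf{751}, Springer, 1979, 108--118.
\bibitem{GS} B.~Green and M.~Sawhney, \emph{Primes of the form $p^2+nq^2$}, arXiv:2410.04189.
\bibitem{GZ} B.~Gross and D.~Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986), 225--320.
\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{Kai} W.~Kai, \emph{Linear patterns of prime elements in number fields}, arXiv:2306.16983 (numbering as in the revised version).
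\bibitem{KaiMit} W.~Kai, \emph{Notes on Mitsui's Prime Number Theorem with Siegel zeros}, arXiv:2209.11816.
\bibitem{Kat} I.~K\'atai, \emph{A remark on a theorem of H.~Daboussi}, Acta Math. Hungar. \textbf{47} (1986), 223--225.
\bibitem{Kla} Z.~Klagsbrun, \emph{Selmer ranks of quadratic twists of elliptic curves with partial rational two-torsion}, arXiv:1201.5408.
\bibitem{KMR} Z.~Klagsbrun, B.~Mazur and K.~Rubin, \emph{Disparity in Selmer ranks of quadratic twists of elliptic curves}, Ann. of Math. \textbf{178} (2013), 287--320.
\bibitem{Kol} V.~A.~Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift II, Birkh\"auser, 1990, 435--483.
\bibitem{KM} P.~Koymans and A.~Morgan, \emph{Constructing Jacobians of rank 1}, arXiv:2509.24937.
\bibitem{KP1} P.~Koymans and C.~Pagano, \emph{Hilbert's tenth problem via additive combinatorics}, arXiv:2412.01768.
\bibitem{KP2} P.~Koymans and C.~Pagano, \emph{Elliptic curves of rank one over number fields}, arXiv:2505.16910.
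\bibitem{MR} B.~Mazur and K.~Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. \textbf{181} (2010), 541--575.
\bibitem{MM} M.~R.~Murty and V.~K.~Murty, \emph{Mean values of derivatives of modular $L$-series}, Ann. of Math. \textbf{133} (1991), 447--475.
\bibitem{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem{OAI} OpenAI, \emph{Goldfeld's analytic density conjecture and the 2-converse for elliptic curves}, preprint, 2026, github.com/openai/math.
\bibitem{Sil} J.~H.~Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Springer, 2009.
\bibitem{Smi} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.
\bibitem{Zyw1} D.~Zywina, \emph{Rank one elliptic curves and rank stability}, arXiv:2505.16960.
\bibitem{Zyw2} D.~Zywina, \emph{On the infinitude of elliptic curves over a number field with prescribed small rank}, arXiv:2602.10865.
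\end{thebibliography}

\end{document}
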